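\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Linear rigidity with bubbling]{Linear Quantitative Rigidity with Bubbling\\ for Almost--CMC Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a linear stability estimate for Alexandrov's theorem that allows bubbling. Every bounded open set in $\R^{n+1}$, $n\ge2$, with smooth boundary $\Sigma$ differs from a finite family of unit balls, in volume, in area and in a $W^{1,1}$ sense, by at most $C(n)(1+|\Sigma|)\|H-n\|_{L^1(\Sigma)}$. No further hypothesis is needed. If the area is bounded and $\delta=\|H-n\|_{L^n(\Sigma)}$ is small, the Hausdorff distance to the spheres is at most $C\delta\log(1/\delta)$ for $n=2$ and $C\delta^{1/(n-1)}$ for $n\ge3$. These rates are optimal. In $\R^3$ we extend the linear $W^{2,2}$--estimate of Bi and Zhou to arbitrary Willmore energy, away from the points where the balls touch. The proof uses a nonlinear torsion problem with bounded flux.
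\end{abstract}

\maketitle

\section{Introduction}

By Alexandrov's theorem, round spheres are the only closed connected embedded hypersurfaces of constant mean curvature in $\R^{n+1}$. A hypersurface whose mean curvature is only close to a constant may instead resemble several equal spheres joined by thin necks. Linear stability estimates have been proved under hypotheses that exclude this bubbling. In this paper we obtain optimal estimates without excluding it.

Throughout, $n\ge2$ and $\Omega\subset\R^{n+1}$ is a nonempty bounded open set with smooth boundary $\Sigma$, not necessarily connected. We write $\nu$ for the outer normal, $A=d\nu$ for the shape operator, $H=\tr A$ for the mean curvature and $\overline H$ for its average. The area measure is $\mu$, and $|\Sigma|=\mu(\Sigma)$. Our starting point is the following result.

\begin{theorem}[Bi--Zhou {\cite[Theorem 1.2]{BZ26}}]\label{thm:BZ}
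Let $\alpha\in(0,\frac12)$. Suppose that a closed connected surface $\Sigma$ immersed in $\R^3$ satisfies $\int_\Sigma H^2\le32\pi(1-\alpha)$, and that $\|H-\overline H\|_{L^2}$ is small in terms of $\alpha$. Then $\Sigma$ is embedded. After scaling it to enclose volume $4\pi/3$ and translating, it has a conformal parametrization $f:\Sph^2\to\Sigma$, with induced metric $e^{2u}g_{\Sph^2}$, such that
\[
\|f-\mathrm{id}\|_{W^{2,2}}+\|u\|_{L^\infty}\le C(\alpha)\|H-\overline H\|_{L^2}.
\]
\end{theorem}

We remove the two--sphere threshold, allow every dimension, and weaken the defect to its $L^1$--norm. To measure the distance from several balls, let $Z\subset\R^{n+1}$ be a finite set and put $d_Z=\min\{1,\dist(\cdot,Z)\}$, with $d_\emptyset=1$. Define
\[
\D(\Omega,Z):=\Bigl\|\one_\Omega-\sum_{z\in Z}\one_{B_1(z)}\Bigr\|_{L^1}
+\bigl||\Sigma|-\#Z\,|\Sph^n|\bigr|+\int_\Sigma d_Z(x-\nu(x))\,d\mu .
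\]
The first term controls both the symmetric difference and the overlap of the balls. The last term controls position and normal together: for a $C^1$--small radial graph over $\partial B_1(z)$, with $Z=\{z\}$, it is comparable to the $W^{1,1}$--norm of the graph function.

\begin{theorem}[Linear rigidity with bubbling]\label{thm:main}
For every $\Omega$ there is a finite set $Z$ such that
\begin{equation}\label{eq:main}
\D(\Omega,Z)\le C(n)\,(1+|\Sigma|)\int_\Sigma|H-n|\,d\mu .
\end{equation}
More precisely, $Z$ can be chosen so that
\begin{equation}\label{eq:onesided}
\D(\Omega,Z)\le C(n)\Bigl[\bigl(|\Sigma|-(n+1)|\Omega|\bigr)_++(1+|\Omega|)^{\frac2{n+1}}\int_\Sigma(n-H)_+\,d\mu\Bigr].
\end{equation}
\end{theorem}

Any other positive reference value of $H$ reduces to $n$ by scaling. A Hausdorff estimate requires the scale--invariant $L^n$--defect, and here the necks change the rate. Put
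\[
\omega_n(\delta):=\begin{cases}\delta\log(1/\delta),&n=2,\\ \delta^{1/(n-1)},&n\ge3.\end{cases}
\]

\begin{theorem}[Optimal Hausdorff estimate]\label{thm:haus}
For $\Lambda>0$ there are $\delta_0,C>0$, depending only on $n$ and $\Lambda$, such that the following holds. If $|\Sigma|\le\Lambda$, $0<\delta\le\delta_0$ and $\|H-n\|_{L^n(\Sigma)}\le\delta$, then there are pairwise disjoint balls $B_1(z)$, $z\in Z$, with $\D(\Omega,Z)\le C\delta$ and
\[
\bigcup_{z\in Z}B_{1-C\delta}(z)\subset\Omega\subset\bigcup_{z\in Z}B_{1+C\omega_n(\delta)}(z),
\qquad
d_{\mathcal H}\Bigl(\Sigma,\bigcup_{z\in Z}\partial B_1(z)\Bigr)\le C\omega_n(\delta).
\]
\end{theorem}

For surfaces we also obtain second order control at every energy level.

\begin{theorem}[$W^{2,2}$--estimate without an energy threshold]\label{thm:W22}
Let $n=2$, $\Lambda>0$ and $\rho\in(0,1)$. There are $\delta_0,C>0$, depending only on $\Lambda$ and $\rho$, such that the following holds. If $\int_\Sigma H^2\le\Lambda$, $0<\delta\le\delta_0$ and $\|H-\overline H\|_{L^2}\le\delta$, then $\overline H>0$. After scaling to $\overline H=2$, Theorem~\ref{thm:haus} applies, and its set $Z$ has these properties.
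\begin{enumerate}
\item[(i)] Let $\Sigma_\rho$ be the set of points of $\Sigma$ that lie in at most one of the balls $B_{1+\rho}(z)$. Then $\|A-\Id\|_{L^2(\Sigma_\rho)}\le C\delta$.
\item[(ii)] If $z\in Z$ is at distance at least $2+2\rho$ from the other centers, then $\Sigma\cap B_{1+\rho}(z)$ has, up to a translation, a conformal parametrization $f$ over $\Sph^2$, with metric $e^{2u}g_{\Sph^2}$, such that $\|f-\mathrm{id}\|_{W^{2,2}}+\|u\|_{L^\infty}\le C\delta$.
\end{enumerate}
\end{theorem}

This contains Theorem~\ref{thm:BZ}. Indeed, below the threshold $\Sigma$ is embedded by Li--Yau \cite{LY}, and $4|\Sigma|\le32\pi(1-\alpha)$ forces $\#Z=1$. So (ii) applies to all of $\Sigma$, and the two normalizations differ by a factor $1+O(\delta)$.

In Section~\ref{sec:sharp} we show that the linear rate, the $L^1$--norm and the growth in $|\Sigma|$ in \eqref{eq:main} are optimal, and that the balls there cannot be required to be disjoint. We also show that $\omega_n$ is optimal, and that the contact regions must be removed in Theorem~\ref{thm:W22}. We do not prove a second order estimate for $n\ge3$.

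\medskip
\textbf{Relation to earlier results on bubbling.}
Ciraolo and Maggi \cite{CM} gave the first quantitative description of bubbling, for the $C^0$--defect. Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN} proved compactness for the $L^2$--defect under uniform mean convexity. The closest results to ours are those of Julin--Niinikoski and Poggesi.

Julin and Niinikoski \cite[Theorem 1.2]{JN} bound the distance from $\Sigma$ to the spheres, and the error in area, by $C\delta^{(n+2)^{-3}}$ in the setting of Theorem~\ref{thm:haus}. They ask for the sharp exponent, and Theorem~\ref{thm:haus} answers this question. Poggesi \cite{Pog} treats the defect $\int(n-H)_+$ under the normalization $|\Sigma|=(n+1)|\Omega|$. For volume and area he obtains the exponent $2/((2n+9)\max\{4,n+1\})$, with a constant depending on the diameter and on $\max H_-$, and he leaves the optimal exponent open. Estimate \eqref{eq:onesided} has exponent one and needs no pointwise bound on $H$.

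\medskip
\textbf{Relation to the perimeter inequality.}
Julin, Morini, Oronzio and Spadaro \cite{JMOS} proved a sharp bound for the perimeter excess in $\R^3$ below the two--ball perimeter. Figalli and Zhang \cite{FZ} proved such a bound in every dimension for sets already close to a ball, in the sense of small excess. Theorem~\ref{thm:main} supplies that closeness, and so extends the inequality of \cite{JMOS} to all dimensions.

\begin{corollary}\label{cor:JMOS}
If $|\Omega|=|B_1|$ and $|\Sigma|\le2^{\frac1{n+1}}|\Sph^n|-\beta$ with $\beta>0$, then for some $z$,
\[
|\Sigma|-|\Sph^n|+|\Omega\,\triangle\,B_1(z)|^2\le C(n,\beta)\,\|H-\overline H\|_{L^2(\Sigma)}^2 .
\]
\end{corollary}

\medskip
\textbf{Strategy of the proof.}
We follow Reilly's approach \cite{Rei} through the torsion function, as quantified in \cite{CM,MP,Pog}. The error term in Reilly's identity is $\int(n-H)q^2$, where $q$ is the boundary flux of the torsion function. An $L^1$--defect does not control it. In Section~\ref{sec:id} we modify the equation where the gradient is large. This makes the flux essentially bounded, and the identity keeps its sign.

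The identity alone gives a square root rate. In Section~\ref{sec:W11} we use that Weinberger's function \cite{Wei} solves a Robin problem whose data are bounded in $L^1$ by the defect itself. Test functions of Boccardo--Gallou\"et type \cite{BG} then give a linear bound for its gradient. This locates the centers and proves Theorem~\ref{thm:main}.

In Section~\ref{sec:haus} we prove Theorem~\ref{thm:haus}, using the normal map as in \cite{MR,JN} for the inner inclusion and a monotonicity argument for the outer one. In Section~\ref{sec:W22} we deduce Theorem~\ref{thm:W22} from a local regularity theorem of Bi and Zhou \cite{BZ22}.

\section{An integral identity with bounded flux}\label{sec:id}

In this section and the next, constants depend only on $n$ unless stated otherwise. We often use the first variation formula $\int_\Sigma\dv_\Sigma Y=\int_\Sigma H\,Y\cdot\nu$.

Call $\phi\in C^\infty([0,\infty))$ a \emph{profile} if $\phi(s)=s^2/2$ on $[0,2]$ and $\eta\le\phi''\le1$ for some $\eta>0$. Then $\Phi(y)=\phi(|y|)$ is smooth and $\eta\,\Id\le D^2\Phi\le\Id$. By the classical theory of uniformly elliptic equations \cite[Chapter 4]{LU}, the problem
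\[
-\dv D\Phi(\nabla v)=n+1\ \text{ in }\Omega,\qquad v=0\ \text{ on }\Sigma
\]
has a unique solution $v\in C^\infty(\overline\Omega)$, and $v\ge0$. We use this regularity only qualitatively. Set
\[
X:=-D\Phi(\nabla v),\qquad \xi:=x-X,\qquad p:=\tfrac12(|X|^2-1)+v,\qquad q:=|X|\big|_\Sigma .
\]
Then $\dv X=n+1$ in $\Omega$ and $X=q\nu$ on $\Sigma$, and $X=-\nabla v$ wherever $|X|\le2$. For $\Omega=B_1(z)$ we have $\xi\equiv z$, $p\equiv0$ and $q\equiv1$.

For the quadratic profile, the next identity is the form of Reilly's formula used in \cite{MP,Pog}.

\begin{lemma}[The identity]\label{lem:id}
The function $Q:=\tr((D\xi)^2)$ is nonnegative, and
\begin{equation}\label{eq:eps}
\begin{split}
\eps&:=\int_\Omega Q+n\int_\Sigma(q-1)^2+\int_\Sigma|H-n|q^2\\
&\phantom{:}=n\bigl(|\Sigma|-(n+1)|\Omega|\bigr)+2\int_\Sigma(n-H)_+q^2 .
\end{split}
\end{equation}
Moreover $\bigl||\Sigma|-(n+1)|\Omega|\bigr|\le\eps/n$.
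\end{lemma}

\begin{proof}
The matrix $DX=-D^2\Phi(\nabla v)D^2v$ is the product of a positive definite matrix and a symmetric one. Its eigenvalues are therefore real, so $Q\ge0$. Let $W=(DX)X-X=-(D\xi)X$. Since $\dv X=n+1$,
\[
\dv W=\tr((DX)^2)-(n+1)=Q .
\]
On $\Sigma$ we have $\nu\cdot(DX)\nu=n+1-\dv_\Sigma X=n+1-Hq$, so $W\cdot\nu=nq-Hq^2$. Now write
\[
nq-Hq^2=-n(q-1)^2+n(1-q)+(n-H)q^2
\]
and use $\int_\Sigma q=(n+1)|\Omega|$. The divergence theorem gives
\[
\int_\Omega Q+n\int_\Sigma(q-1)^2=n\bigl(|\Sigma|-(n+1)|\Omega|\bigr)+\int_\Sigma(n-H)q^2 ,
\]
and both claims follow.
\end{proof}

\begin{lemma}[Choice of the profile]\label{lem:profile}
There is a profile, depending on $\Omega$, for which
\[
\int_\Sigma(n-H)_+q^2\le C(1+|\Omega|)^{\frac2{n+1}}\int_\Sigma(n-H)_+ .
\]
\end{lemma}

\begin{proof}
By the Sobolev inequality, $\int_\Omega v\le C_S|\Omega|^{1/(n+1)}\int_\Omega|\nabla v|$. Put $M=2+2(n+1)C_S|\Omega|^{1/(n+1)}$. For $\eta\in(0,1)$ take a profile with $\phi''=1$ on $[0,M]$ and $\phi''=\eta$ on $[2M,\infty)$. Then $\phi'(s)\le2M+\eta s$ and $s\phi'(s)\ge Ms-M^2$. Testing the equation with $v$ gives
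\[
M\int_\Omega|\nabla v|-M^2|\Omega|\le\int_\Omega|X||\nabla v|=(n+1)\int_\Omega v\le\frac M2\int_\Omega|\nabla v| .
\]
Hence $|\nabla v|$, $|X||\nabla v|$ and $\Phi(\nabla v)\le|X||\nabla v|$ are bounded in $L^1(\Omega)$ independently of $\eta$.

Fix a smooth field $Y$ on $\overline\Omega$ with $Y=\nu$ on $\Sigma$. Then
\[
\dv\bigl(\Phi(\nabla v)Y+(Y\cdot\nabla v)X\bigr)=\Phi(\nabla v)\dv Y+(n+1)Y\cdot\nabla v+\nabla v\cdot(DY)X .
\]
On $\Sigma$, with $s=|\nabla v|$, the normal component of this field is $\phi(s)-s\phi'(s)\le-\eta s^2/2$. Therefore $\eta\int_\Sigma|\nabla v|^2\le C(\Omega)$. Since $q^2\le8M^2+2\eta^2|\nabla v|^2$,
\[
\int_\Sigma(n-H)_+q^2\le8M^2\int_\Sigma(n-H)_++C(\Omega)\,\eta\,\max_\Sigma(n-H)_+ .
\]
It remains to choose $\eta$ small.
\end{proof}

The $L^1$--defect does not bound the diameter, so we need a substitute for Minkowski's formula.

\begin{lemma}[Area and volume]\label{lem:mink}
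We have $|\Sigma|-(n+1)|\Omega|\le C(1+|\Sigma|)\int_\Sigma|H-n|$.
\end{lemma}

\begin{proof}
Write $\delta=\int_\Sigma|H-n|$. The monotonicity formula \cite[\S17]{Sim} gives
\[
\frac d{ds}\bigl(s^{-n}\mu(B_s(x))\bigr)\ge-s^{-n}\int_{B_s(x)}|H|\,d\mu .
\]
So there is $\theta=\theta(n)>0$ such that every point $x$ of $\Sigma_0:=\{x\in\Sigma:\mu(B_1(x))<\theta\}$ is the center of a closed ball $B$ of radius less than one with $\int_B|H|\,d\mu>(n+1)\mu(B)$. For this ball, $\mu(B)\le\int_B|H-n|\,d\mu$. Besicovitch's covering theorem gives $\mu(\Sigma_0)\le C\delta$.

A maximal $2$--separated subset of $\Sigma\setminus\Sigma_0$ has at most $|\Sigma|/\theta$ points. Hence for each $i$ there is a smooth $\gamma_i:\R\to[0,1]$ with $\int\gamma_i\le C|\Sigma|$ and $\gamma_i(x_i)=1$ for all $x\in\Sigma\setminus\Sigma_0$. Let $Y_i(x)=\int_0^{x_i}\gamma_i$. Then $|Y|\le C|\Sigma|$ and $0\le DY\le\Id$, with $DY=\Id$ on $\Sigma\setminus\Sigma_0$. Thus
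\[
n(|\Sigma|-C\delta)\le\int_\Sigma\dv_\Sigma Y=n\int_\Omega\dv Y+\int_\Sigma(H-n)Y\cdot\nu\le n(n+1)|\Omega|+C|\Sigma|\delta .\qedhere
\]
\end{proof}

\section{$W^{1,1}$--Estimate}\label{sec:W11}

Fix any profile and let $\eps$ be as in \eqref{eq:eps}. Put
\[
r:=2^{-10},\qquad G:=\{x\in\overline\Omega:|p|<\tfrac14\}.
\]

\begin{proposition}\label{prop:key}
There is a finite set $Z$ with $\D(\Omega,Z)\le C\eps$. Moreover, each $z\in Z$ satisfies
\begin{equation}\label{eq:core}
|B_r(z)\setminus G|+\int_{B_r(z)\cap G}|\xi-z|\le C\eps .
\end{equation}
\end{proposition}

On $G$ we have $|X|^2<3/2$ and $v<3/4$, so $X=-\nabla v$ there. Thus on $G$ the map $\xi$ is harmonic, $D\xi$ is symmetric and $Q=|D\xi|^2$. Also $\nabla p$ equals the field $W$ from the proof of Lemma~\ref{lem:id}. Consequently
\begin{equation}\label{eq:p}
\begin{gathered}
\nabla p=-(D\xi)X,\qquad\Delta p=|D\xi|^2\qquad\text{on }G,\\
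p=\tfrac12(q^2-1),\qquad\partial_\nu p=-nq(q-1)+(n-H)q^2\qquad\text{on }\Sigma\cap G .
\end{gathered}
\end{equation}
In particular $|\nabla p|\le2|D\xi|$ on $G$. Fix an even function $\zeta\in C_c^\infty((-\frac14,\frac14))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac18,\frac18]$.

\begin{lemma}[Linear bounds for $p$]\label{lem:p}
We have
\[
\int_\Sigma|q-1|+\int_\Omega\min\{|p|,1\}+\int_G|\nabla p|\le C\eps .
\]
\end{lemma}

\begin{proof}
Let $\psi$ be Lipschitz on $\overline\Omega$, with $|\psi|\le1$ and $\psi p\ge0$. Apply the divergence theorem to $\zeta(p)\psi\nabla p$. The terms containing $\Delta p$, $\zeta'(p)$ or $n-H$ are bounded by $C\eps$, so \eqref{eq:p} gives
\begin{equation}\label{eq:test}
n\int_\Sigma\zeta(p)|\psi|\,q|q-1|+\int_\Omega\zeta(p)\nabla\psi\cdot\nabla p\le C\eps .
\end{equation}

\emph{The first term.} Take $\psi=\tanh(p/s)$ and let $s\downarrow0$. This bounds the integral of $|q-1|$ over $\Sigma\cap\{|p|\le\frac18\}$, where $q\ge\frac12$. On the rest of $\Sigma$ we have $|q-1|\le10(q-1)^2$, and we use \eqref{eq:eps}.

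\emph{The second term.} Let $\Psi_s(t)=\int_0^t\zeta(\tau)\tanh(\tau/s)\,d\tau$. Then $|\Psi_s'|\le1$ and $\Psi_s''\ge-C$. Since $X+\nabla v=0$ on $G$,
\[
\dv\bigl(\Psi_s(p)X+v\nabla\Psi_s(p)\bigr)=(n+1)\Psi_s(p)+v\Delta\Psi_s(p)\ge(n+1)\Psi_s(p)-C|D\xi|^2\one_G .
\]
The normal component on $\Sigma$ is $q\Psi_s(p)\le C|q-1|$. Letting $s\downarrow0$ we obtain $\int_\Omega\Psi(p)\le C\eps$, where $\Psi(t)=\int_0^{|t|}\zeta$ is comparable to $\min\{|t|,1\}$.

\emph{The third term.} The set $G\cap\{|p|>\frac18\}$ has volume at most $C\eps$, and $|\nabla p|\le1+|D\xi|^2$ on it. So it suffices to bound $I:=\int_\Omega\zeta(p)|\nabla p|$. The function $f=\Psi(p)\one_\Omega$ has $BV(\R^{n+1})$--norm at most $I+C\eps$, and we may assume $f\not\equiv0$. Put $\beta=1/n$. For each unit lattice cube $K$, with center $x_K$, let $m_K=\|f\|_{L^{1+\beta}(K)}$. The Sobolev inequality on cubes gives $\sum m_K\le C(I+\eps)$. The weight $s(x)=\sum_Km_Ke^{-|x-x_K|}$ is positive and satisfies $|\nabla s|\le s$, and $s\ge cm_K$ on $K$. Hence
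\begin{equation}\label{eq:weight}
\int\bigl(s+f^{1+\beta}s^{-\beta}\bigr)\le C\sum m_K\le C(I+\eps).
\end{equation}
In \eqref{eq:test} take $\psi=h(p/s)$, where $h(t)=\operatorname{sgn}(t)\,(1-(1+|t|)^{-\beta})$. With $w=h'(p/s)/s$,
\[
\nabla\psi\cdot\nabla p\ge w\bigl(|\nabla p|^2-|p||\nabla p|\bigr)\ge\tfrac12w|\nabla p|^2-\tfrac12wp^2,\qquad wp^2\le|p| .
\]
Therefore $\int_\Omega\zeta(p)w|\nabla p|^2\le C\eps$. On $G$ we have $|p|\le2f$, so $1/w\le C(s+f^{1+\beta}s^{-\beta})$. The Cauchy--Schwarz inequality and \eqref{eq:weight} give $I^2\le C\eps(I+\eps)$, and so $I\le C\eps$.
\end{proof}

We next locate the centers. Define
\[
\begin{gathered}
T:=\{x\in\Omega:|p|<\tfrac1{16},\ |X|<\tfrac r4\},\\
\lambda_y:=\int_{\Omega\cap B_{8r}(y)}\Bigl(\min\{|p|,1\}+\bigl(|\nabla p|+|D\xi|^2\bigr)\one_G\Bigr).
\end{gathered}
\]

\begin{lemma}[Local alternative]\label{lem:local}
For each $y\in\R^{n+1}$ at least one of the following holds.
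\begin{enumerate}
\item[(i)] $|T\cap B_r(y)|\le C\lambda_y$.
\item[(ii)] $|B_{4r}(y)\setminus G|\le\frac12|B_r|$, and there is $z_y\in B_{2r}(y)$ with
\[
|B_{4r}(y)\setminus G|+\int_{B_{4r}(y)\cap G}|\xi-z_y|\le C\lambda_y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=0$, $B=B_{8r}$ and $\lambda=\lambda_0$. We may assume that $\lambda$ is smaller than any given dimensional constant, since otherwise (i) holds.

\emph{Step 1: a cutoff.} The function $w=\zeta(p)v\one_\Omega$ is Lipschitz on $\R^{n+1}$, with $|\nabla w|\le2+C|\nabla p|\one_G$. Integrating along segments and using $32r=\frac1{32}$, we get
\[
\int_B\int_B\bigl(|w(x)-w(x')|-\tfrac1{32}\bigr)_+\,dx\,dx'\le C\lambda .
\]
On $T$ we have $w=v>\frac38$. So if $w\le\frac5{16}$ on half of $B$, then (i) holds. Otherwise the set $S=B\cap\{w<\frac14\}$ has $|S|\le C\lambda$, and we assume this from now on. Note that $B\setminus S\subset G$.

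Let $\chi=\theta(w)$, where $\theta:\R\to[0,1]$ is smooth, $\theta=0$ on $(-\infty,\frac18]$ and $\theta=1$ on $[\frac14,\infty)$. Then $\chi\in C_c^\infty(\Omega\cap G)$, and in $B$ we have $|\nabla\chi|\le C(1+|D\xi|)\one_{S\cap G}$. Hence
\begin{equation}\label{eq:chi}
\int_B\bigl(1-\chi+|\nabla\chi|+|\nabla\chi|^2\bigr)\le C\lambda .
\end{equation}

\emph{Step 2: a square root estimate.} Since $|\xi|\le2$ on $B\cap G$, we have $\int_B|D(\chi\xi)|^2\le C\lambda$. By the Poincar\'e inequality, the mean $a$ of $\chi\xi$ over $B$ satisfies
\begin{equation}\label{eq:sqrt}
\int_B|\chi\xi-a|^2+\int_B\chi^2|\xi-a|^2\le C\lambda .
\end{equation}
Thus either (i) holds or $|\xi-a|\le r/4$ at some point of $T\cap B_r$. In the second case, which we now assume, $|a|<3r/2$.

\emph{Step 3: the linear estimate.} As $\xi$ is harmonic on the support of $\chi$,
\[
\Delta(\chi\xi)=\dv(\xi\otimes\nabla\chi)+(D\xi)\nabla\chi .
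\]
By \eqref{eq:chi}, both $\xi\otimes\nabla\chi$ and $(D\xi)\nabla\chi$ have $L^1(B)$--norm at most $C\lambda$. Taking Newtonian potentials of their restrictions to $B$, we can write $\chi\xi=b+e$ in $B$, with $b$ harmonic and $\|e\|_{L^1(B)}\le C\lambda$.

Let $L=(x-a)\cdot\nabla$. Since $x-a=X+(\xi-a)$, equation \eqref{eq:p} gives
\[
L(\chi\xi)=\xi\,L\chi-\chi\nabla p+\chi(D\xi)(\xi-a).
\]
By \eqref{eq:chi} and \eqref{eq:sqrt}, $\|L(\chi\xi)\|_{L^1(B)}\le C\lambda$. The map $Lb=L(\chi\xi)-Le$ is harmonic, so it is unchanged by convolution with a radial mollifier supported in $B_r$. It follows that $|D(Lb)|\le C\lambda$ on $B_{4r}$. Since $Lb(a)=0$,
\[
|b(x)-b(a)|=\Bigl|\int_0^1(Lb)(a+t(x-a))\,\frac{dt}t\Bigr|\le C\lambda\qquad(x\in B_{4r}).
\]
Put $z_0=b(a)$. Then $\int_{B_{4r}}|\chi\xi-z_0|\le C\lambda$, and \eqref{eq:sqrt} gives $|z_0-a|\le C\sqrt\lambda\le r/2$. Together with $|S|\le C\lambda$, this proves (ii).
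\end{proof}

\begin{lemma}[Transport to the boundary]\label{lem:transport}
For any finite set $Z$, the function $g=d_Z(\xi)$ satisfies
\[
\int_\Omega g+\int_\Sigma g\le C\eps+C\int_Tg .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:p}, $|X\cdot\nabla g|\le|(D\xi)X|=|\nabla p|$ a.e.\ on $G$. So $\tilde g=\zeta(p)g$ satisfies $\int_\Omega|X\cdot\nabla\tilde g|\le C\eps$, by Lemma~\ref{lem:p}. Take $K=16(n+2)/r^2$. The divergence theorem for $e^{Kv}\tilde gX$ gives
\[
\int_\Sigma q\tilde g+\int_\Omega e^{Kv}\bigl(K|X|^2-(n+1)\bigr)\tilde g=\int_\Omega e^{Kv}X\cdot\nabla\tilde g\le C\eps .
\]
The bracket is at least one where $|X|\ge r/4$. Also $|\{|p|\ge\frac1{16}\}|\le C\eps$, and $g\le q\tilde g+C|q-1|$ on $\Sigma$. The claim follows from Lemma~\ref{lem:p}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\emph{Step 1: the centers.} Let $\mathcal Y$ be a maximal $r$--separated subset of $\R^{n+1}$. The balls $B_r(y)$, $y\in\mathcal Y$, cover $\R^{n+1}$, and $\sum_{\mathcal Y}\lambda_y\le C\eps$ by Lemma~\ref{lem:p}. Let $\mathcal Y_1$ be the finite set of $y\in\mathcal Y$ for which (i) of Lemma~\ref{lem:local} fails. Let $Z$ be a maximal $r$--separated subset of $\{z_y:y\in\mathcal Y_1\}$. Then \eqref{eq:core} holds.

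For $y\in\mathcal Y_1$ choose $y'\in\mathcal Y_1$ with $z_{y'}\in Z$ and $|z_y-z_{y'}|<r$. The ball $B_r(z_y)$ lies in $B_{4r}(y)\cap B_{4r}(y')$, and at least half of it lies in $G$. So (ii) gives $|z_y-z_{y'}|\le C(\lambda_y+\lambda_{y'})$, and hence $\int_{T\cap B_r(y)}d_Z(\xi)\le C(\lambda_y+\lambda_{y'})$. Each $y'$ occurs a bounded number of times, since $|y-y'|<5r$. Summing, and using (i) on $\mathcal Y\setminus\mathcal Y_1$, we get $\int_Td_Z(\xi)\le C\eps$. By Lemma~\ref{lem:transport},
\begin{equation}\label{eq:g}
\int_\Omega d_Z(\xi)+\int_\Sigma d_Z(\xi)\le C\eps .
\end{equation}
On $\Sigma$ we have $|\xi-(x-\nu)|=|q-1|$, so the third term of $\D$ is at most $C\eps$.

\emph{Step 2: separating the bubbles.} Take $\vartheta\in C_c^\infty(B_{r/2})$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $B_{r/4}$. For $z\in Z$ put
\[
\varphi_z:=\zeta(p)\,\vartheta(\xi-z)\,\one_\Omega .
\]
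These functions have disjoint supports, and $\varphi_z$ is supported in $B_2(z)$. By Lemma~\ref{lem:p} and \eqref{eq:g}, the set where $|p|>\frac18$ or $d_Z(\xi)\ge r/4$ has volume at most $C\eps$. Using $|D\xi|\le1+|D\xi|^2$ on this set, we obtain
\[
\Bigl\|\one_\Omega-\sum_z\varphi_z\Bigr\|_{L^1}+\sum_z\int_\Omega|\nabla\varphi_z|\le C\eps .
\]
At points of $\Sigma$ where the inner trace of $\varphi_z$ is nonzero, $\bigl||x-z|-1\bigr|\le d_Z(\xi)+|q-1|$. Therefore
\[
\sum_z\int\bigl||x-z|-1\bigr|\,d|D\varphi_z|\le C\eps .
\]
Also, (ii) gives $\int_{B_r(z)}|\varphi_z-1|\le C\lambda_y$ for $z=z_y$.

\emph{Step 3: comparison with balls.} Every $\varphi\in BV$ with compact support in $B_2$ satisfies
\[
\|\varphi-\one_{B_1}\|_{L^1}\le C\int\bigl||x|-1\bigr|\,d|D\varphi|+C\int_{B_r}|\varphi-1| .
\]
Indeed, by approximation we may take $\varphi$ smooth. Along each ray, $|\varphi(t)|\le\int_t^2|\varphi'|$ for $1<t<2$, and $|\varphi(t)-1|\le|\varphi(t_0)-1|+\int_{r/2}^t|\varphi'|$ for $r/2<t_0<r<t<1$. Integrating in $t$, $t_0$ and the direction gives the inequality.

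Applying it to each $\varphi_z$ bounds the first term of $\D$ by $C\eps$. The second term is then bounded by the last assertion of Lemma~\ref{lem:id}, since $|\Sph^n|=(n+1)|B_1|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:key} with the profile of Lemma~\ref{lem:profile}. Then \eqref{eq:eps} gives \eqref{eq:onesided}. By the isoperimetric inequality and $n\ge2$, we have $(1+|\Omega|)^{2/(n+1)}\le C(1+|\Sigma|)$. So \eqref{eq:main} follows from Lemma~\ref{lem:mink}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:JMOS}]
Let $\mathrm{Exc}(\Omega)=\int_\Sigma(1-\nu\cdot x/|x|)$. For $|\Omega|=|B_1|$, Figalli and Zhang \cite[Lemma 2.2 and Theorem 1.3]{FZ} prove two facts. First,
\[
|\Sigma|-|\Sph^n|\le\mathrm{Exc}(\Omega)\le|\Sigma|-|\Sph^n|+C|\Omega\triangle B_1|^{\frac n{n+1}} .
\]
Second, if $\mathrm{Exc}(\Omega)$ is smaller than a dimensional constant, then after a translation $\mathrm{Exc}(\Omega)+|\Omega\triangle B_1|^2\le C\|H-\overline H\|_{L^2}^2$.

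We may assume that $\delta=\|H-\overline H\|_{L^2}$ is small, since the left side of the claim is bounded. For $|\Omega|=|B_1|$ and bounded area, \cite[Lemma 2.4(i)]{JN} gives $1/C-C\delta\le\overline H\le C+C\delta$. Apply Theorem~\ref{thm:main} at the scale $R=n/\overline H$, and let $N=\#Z$. Then $NR^{n+1}=1+O(\delta)$ and
\[
|\Sigma|=NR^n|\Sph^n|+O(\delta)=N^{\frac1{n+1}}|\Sph^n|+O(\delta).
\]
Hence $N=1$ and $R=1+O(\delta)$. After a translation the excess is small by the first fact, and the second fact finishes the proof.
\end{proof}

\section{Controlling the Hausdorff distance by the critical defect}\label{sec:haus}

In this section we assume the hypotheses of Theorem~\ref{thm:haus}. Constants depend on $n$ and $\Lambda$, and $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in $\Omega$. We write $\omega=\omega_n(\delta)$, so that $\delta\le\omega$ and $\delta\le\omega^{n-1}$. For small $\delta$, \cite[Lemma 3.2]{JN} gives the density bound
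\begin{equation}\label{eq:density}
\mu(B_s(x))\ge cs^n\qquad(x\in\Sigma,\ 0<s\le c).
\end{equation}

We now use the quadratic profile $\phi(s)=s^2/2$. Thus $X=-\nabla v$, $\xi$ is harmonic, and \eqref{eq:p} holds on all of $\Omega$ and $\Sigma$. Put
\[
\sigma:=\frac{n+1}{n-1},\qquad f:=\bigl(\sqrt{1+2p}-1\bigr)_+ .
\]
Since $1+2p=|X|^2+2v$, we have $|X|\le1+f$, $|\nabla f|\le|D\xi|$ and $f^2+2f=2p_+$. On $\Sigma$ we have $f=(q-1)_+$.

\begin{lemma}[Energy estimates]\label{lem:energy}
We have $\eps\le C\delta$ and $\|f\|_{W^{1,2}(\Omega)}+\|f\|_{L^{2\sigma}(\Omega)}\le C\sqrt\delta$. For $s>0$, the truncation $p_s=\max\{-s,\min\{p,s\}\}$ satisfies $\|p_s\|_{W^{1,2}(\Omega)}^2\le Cs\delta$.
\end{lemma}

\begin{proof}
Let $a\ge1$, and let $\Gamma\ge0$ be smooth. The divergence theorem for $f^a(1+f)^{-1}\Gamma X$ gives the trace inequality
\begin{equation}\label{eq:trace}
\int_\Sigma f^a\Gamma\le C_a\int_\Omega\Bigl(f^{a-1}(f+|\nabla f|)\Gamma+f^a|\nabla\Gamma|\Bigr).
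\end{equation}
Take $\Gamma=1$ and $a=1+\sigma=\frac{2n}{n-1}$. The Sobolev inequality for $f^a\one_\Omega\in BV$ yields
\[
\|f\|_{L^{2\sigma}(\Omega)}^a+\int_\Sigma f^a\le C\|f\|_{L^{2\sigma}(\Omega)}^{a-1}\|f\|_{W^{1,2}} .
\]
Hence
\begin{equation}\label{eq:sob}
\|f\|_{L^{2\sigma}(\Omega)}+\|f\|_{L^a(\Sigma)}\le C\|f\|_{W^{1,2}} .
\end{equation}
Since $|\Omega|\le C$, we have $\int_\Omega|\nabla v|^2=(n+1)\int_\Omega v\le C$. So $\int_\Omega p_+\le C$ and $\|f\|_{W^{1,2}}^2\le\eps+C$. By \eqref{eq:eps}, Lemma~\ref{lem:mink} and H\"older's inequality,
\[
\eps\le C\delta+4\int_\Sigma|H-n|(1+f^2)\le C\delta+4\delta\|f\|_{L^a(\Sigma)}^2\le C\delta(1+\eps).
\]
Thus $\eps\le C\delta$. Next, Lemma~\ref{lem:p} gives
\[
\|f\|_{W^{1,2}}^2\le C\delta+\int_{\{p>1\}}f^2\le C\delta+C\delta^{\frac2{n+1}}\|f\|_{L^{2\sigma}}^2 ,
\]
and the last term is absorbed by \eqref{eq:sob}. This proves the bounds for $f$.

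Since $p\ge-\frac12$, and $p\le Cf^2$ where $p>1$, it follows that $\int_\Omega|p|\le C\delta$. Hence $\int_\Omega p_s^2\le Cs\delta$. Finally, testing \eqref{eq:p} with $p_s$ gives $\int_\Omega|\nabla p_s|^2\le s\eps$.
\end{proof}

Let $Z$ be the set from Proposition~\ref{prop:key}, and let $F=\bigcup_ZB_1(z)$. Then $\D(\Omega,Z)\le C\delta$ and $\#Z\le C$. The first term of $\D$ shows that distinct centers satisfy $|z-z'|\ge2-o(1)$. The third term and \eqref{eq:density} show that $Z\ne\emptyset$ and that $\Sigma$ lies within $o(1)$ of $\bigcup_Z\partial B_1(z)$. A ball that misses $\Sigma$ lies either inside or outside $\Omega$. Using the first term again, we conclude that
\begin{equation}\label{eq:rough}
B_{1-o(1)}(z)\subset\Omega\quad(z\in Z),\qquad t:=\max_{\overline\Omega}\dist(\cdot,F)=o(1).
\end{equation}

\begin{lemma}[Inner balls]\label{lem:inner}
There is $m\le C\delta$, $m>0$, such that the balls $B_{1-m}(z)$, $z\in Z$, are contained in $\Omega$ and pairwise disjoint.
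\end{lemma}

\begin{proof}
\emph{Inclusion.} Let $z=0$, and suppose that $m:=1-\dist(0,\Sigma)>0$. By \eqref{eq:rough}, $m=o(1)$. Each $y\in\overline B_{m/8}$ can be written as $y=x-s\nu(x)$, where $x$ is a nearest point of $\Sigma$ and $|s-(1-m)|\le m/8$. Let $E$ be the compact set of these nearest points. For $x\in E$ we have $3m/4\le|x-\nu|\le5m/4$. So $d_Z(x-\nu)\ge3m/4$, and $\mu(E)\le C\delta/m$.

At such a pair $(x,s)$, the principal curvatures satisfy $1-s\kappa_i\ge0$. The Jacobian of $(x,s)\mapsto x-s\nu(x)$ is therefore
\[
\prod_i(1-s\kappa_i)\le(1-sH/n)^n\le(2m+|H-n|)^n .
\]
The area formula gives $m^{n+1}\le Cm(m^{n-1}\delta+\delta^n)$, so $m\le C\delta$. From now on $m=C\delta$ is a common bound for all centers.

\emph{Disjointness.} Suppose two of the balls meet. Choose coordinates in which their centers are $\pm le$, with $|e|=1$ and $1-o(1)\le l<1-m$. Then $0\in\Omega$, so $R:=\dist(0,\Sigma)>0$. All other centers have norm at least $\sqrt3-o(1)$, so \eqref{eq:rough} implies $R=o(1)$. Points of $\Sigma$ lie outside both balls, which gives
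\[
|x\cdot e|\le|x|^2\qquad(x\in\Sigma).
\]
Let $\Psi=|x|^2-(2n+1)(x\cdot e)^2$. Put $h=(9R^2-\Psi)_+$ on $\Sigma\cap B_{4R}$ and $h=0$ on the rest of $\Sigma$. Then $h$ is Lipschitz, $h\le9R^2$, and $h\ge5R^2$ on $\Sigma\cap B_{2R}$. We have
\[
\dv_\Sigma\nabla\Psi=2n-2(2n+1)|e^\top|^2,
\]
which is at most $-1$ if $|e^\top|^2\ge\frac12$. If $|e^\top|^2<\frac12$, then every $y\perp e$ satisfies $|y^\top|\ge|y|/\sqrt2$. On $\Sigma\cap B_{4R}$ the vector $\nabla\Psi$ is within $O(R^2)$ of a vector orthogonal to $e$ of length at least $2R(1-o(1))$. So in this case $|\nabla_\Sigma\Psi|\ge R$. With $j=9(2n+1)$, in both cases
\[
\dv_\Sigma(-h^j\nabla\Psi)=jh^{j-1}|\nabla_\Sigma\Psi|^2-h^j\dv_\Sigma\nabla\Psi\ge h^j .
\]
The first variation formula now gives
\[
\int_\Sigma h^j\le CR\int_\Sigma|H|h^j\le CR\int_\Sigma h^j+CR\delta\,(9R^2)^{\frac jn}\Bigl(\int_\Sigma h^j\Bigr)^{\frac{n-1}n}.
\]
Hence $\int_\Sigma h^j\le C\delta^nR^{n+2j}$. But \eqref{eq:density} gives $\int_\Sigma h^j\ge cR^{n+2j}$, a contradiction for small $\delta$.
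\end{proof}

Put $s_0:=m+\omega\le C\omega$ and $U:=\Omega\setminus\bigcup_Z\overline B_{1-s_0}(z)$.

\begin{lemma}[The torsion function]\label{lem:v}
For $z\in Z$ we have $\bigl|v-\frac12(1-|x-z|^2)\bigr|\le C\omega$ on $\overline B_{1-s_0}(z)$. On $U$ we have $v\le C(\omega+t^2)$.
\end{lemma}

\begin{proof}
Let $z=0$, $B'=B_{1-m}$ and $k=v-\frac12(1-|x|^2)$. Then $k$ is harmonic and $\nabla k=\xi$. The Sobolev--Poincar\'e inequality on $B'$ and \eqref{eq:core} give $\|\xi\|_{L^{2\sigma}(B')}\le C\sqrt\delta$. In particular the harmonic map $\xi$ is bounded on $B_r$. Using \eqref{eq:core} again, $\int_{B_r}|\xi|\le C\delta$, so $|\xi|\le C\delta$ on $B_{r/2}$.

Consider the harmonic function
\[
\ell:=x\cdot\nabla k-k=\tfrac12|\xi|^2-p .
\]
Lemma~\ref{lem:energy} and the Sobolev inequality on $B'$ give $|B'\cap\{|p|>s\}|\le C(\delta/s)^\sigma$ for all $s>0$. Since $\||\xi|^2\|_{L^\sigma(B')}\le C\delta$, the weak $L^\sigma(B')$--norm of $\ell$ is at most $C\delta$. As $\sigma>1$, the mean value property yields
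\[
|\ell(x)|\le C\delta\,(1-m-|x|)^{1-n}\qquad(x\in B').
\]
In particular $|k(0)|=|\ell(0)|\le C\delta$, so $|k|\le C\delta$ on $B_{r/2}$. The radial derivative of $k/|x|$ is $\ell/|x|^2$. Integrating outward gives, on $\overline B_{1-s_0}$,
\[
|k|\le C\delta\Bigl(1+\int_\omega^1s^{1-n}\,ds\Bigr)\le C\omega .
\]

It follows that $v<C_1\omega$ on $\partial U$ for some constant $C_1$. So $w=(v-C_1\omega)_+\one_U$ satisfies $\Delta w\ge-(n+1)$ on $\R^{n+1}$. The set $U$ lies within distance $s_0+t$ of a bounded number of unit spheres. Hence it occupies at most half of any ball of radius $R=C_2(s_0+t)$, if $C_2$ is large. The mean value inequality at a maximum point gives $\max w\le\frac12\max w+R^2$, which proves the second claim.
\end{proof}

\begin{lemma}[Outer balls]\label{lem:outer}
We have $t\le C\omega$.
\end{lemma}

\begin{proof}
Assume $t\ge\omega$. By \eqref{eq:rough} and the separation of the centers, at most two centers lie within distance $1+2t$ of any point. At a point at distance $t$ from $F$, moving orthogonally to the directions of these centers increases $\dist(\cdot,F)$. So the maximum $t$ is attained on $\Sigma$, say at $0$. Note that $\Omega\cap B_t\subset U$.

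Take a cutoff $\chi\in C_c^\infty(B_t)$ with $0\le\chi\le1$, $\chi=1$ on $B_{t/2}$ and $|\Delta\chi|\le Ct^{-2}$. By Lemma~\ref{lem:v},
\begin{equation}\label{eq:qsmall}
\int_{\Sigma\cap B_{t/2}}q\le\int_\Sigma q\chi=\int_\Omega\bigl((n+1)\chi+v\Delta\chi\bigr)\le Ct^n\Bigl(t+\frac\omega t\Bigr).
\end{equation}

For a smooth field $Y$, the field $(\dv Y)X-(DY)X$ has divergence $n\dv Y+\tr(DY\,D\xi)$ and normal component $q\dv_\Sigma Y$. Comparing with the first variation formula, we find
\begin{equation}\label{eq:defect}
\int_\Sigma(1-q)\dv_\Sigma Y=\int_\Sigma(H-n)Y\cdot\nu-\int_\Omega\tr(DY\,D\xi).
\end{equation}
Choose $Y=\Gamma x$ with $\Gamma=(t^2+|x|^2)^{-n/2}$. Then $0\le\dv_\Sigma Y\le n\Gamma$, and $\dv_\Sigma Y\ge ct^{-n}$ on $B_{t/2}$. Also $|Y|\le t^{1-n}$ and $|DY|\le C\Gamma$. By scaling,
\[
\|\Gamma\|_{L^2(\R^{n+1})}+\|\nabla\Gamma\|_{L^{(2\sigma)'}(\R^{n+1})}=Ct^{(1-n)/2}.
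\]
Put $\tau=\delta t^{1-n}\le\omega/t\le1$. The right side of \eqref{eq:defect} is at most $C\sqrt\tau$. By \eqref{eq:trace} with $a=1$ and Lemma~\ref{lem:energy}, $\int_\Sigma f\Gamma\le C\sqrt\tau$. Since $1-q\ge-f$, the bounds \eqref{eq:density} and \eqref{eq:qsmall} show that the left side of \eqref{eq:defect} is at least $c-C(t+\omega/t)-C\sqrt\tau$. Thus $c\le C(t+\sqrt{\omega/t})$. As $t=o(1)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haus}]
Lemmas~\ref{lem:inner} and~\ref{lem:outer} give the two inclusions, and show that $\Sigma$ lies within $C\omega$ of the spheres. Conversely, suppose that $x\in\partial B_1(z)$ and that $B_R(x)$ misses $\Sigma$, where $R=K\omega$ and $K$ is a large constant. Then $B_R(x)\subset\Omega$. By Lemma~\ref{lem:v}, the ball $B_{R/2}(x)$ contains a point where $v\le C\omega$ and a point where $v\ge R/8-C\omega$. Harnack's inequality gives $R\le C(\omega+R^2)$, which is false for large $K$ and small $\delta$. This proves the Hausdorff bound.

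It remains to make the unit balls disjoint. Join two centers if their distance is less than $3$. Dilate each connected component of this graph about one of its points by the factor $(1-m)^{-1}$. By Lemma~\ref{lem:inner}, the new centers are at mutual distance at least $2$. Each center has moved by at most $C\delta$, so all the estimates persist.
\end{proof}

\section{From the $W^{1,1}$--estimate to the $W^{2,2}$--estimate}\label{sec:W22}

Let $n=2$, let $D$ be the unit disc, and let $D_{1/2}$ be the concentric disc of radius $\frac12$. We use three known results.

\begin{enumerate}
\item[(a)] \emph{Critical Allard regularity} \cite[Theorem 1.1]{BZ22}. Suppose $0\in\Sigma$, $\mu(B_1)\le(1+\kappa)\pi$ and $\|H\|_{L^2(B_1)}\le\kappa$, with $\kappa$ small. Then there is a conformal map $f:D\to\Sigma$ with bi-Lipschitz constants $1\pm\psi$, such that $\Sigma\cap B_{1-\psi}\subset f(D)$ and $\|f-i\|_{W^{2,2}(D)}\le\psi$. Here $i$ is a linear isometric embedding, and $\psi\to0$ as $\kappa\to0$.
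\item[(b)] \emph{Wente's inequality} \cite{Wen}. For $a\in W_0^{1,2}(D;\R^3)$ and $N\in W^{1,2}\cap L^\infty(D;\R^3)$,
\[
\Bigl|\int_DN\cdot(\partial_1a\times\partial_2a)\Bigr|\le C\|\nabla N\|_{L^2}\|\nabla a\|_{L^2}^2 .
\]
\item[(c)] \emph{Nearly umbilical surfaces} \cite{DLM1,DLM2}. Let $S\subset\R^3$ be a closed connected surface of area $4\pi$ whose trace--free shape operator $A^\circ$ is small in $L^2$. Then, up to a translation, $S$ has a conformal parametrization over $\Sph^2$ with $\|f-\mathrm{id}\|_{W^{2,2}}+\|u\|_{L^\infty}\le C\|A^\circ\|_{L^2}$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:W22}]
Constants now depend on $\Lambda$ and $\rho$. On the set where $\Sigma$ touches the boundary of its convex hull, $H\ge0$ and the integral of $H^2$ is at least $16\pi$. Hence $\overline H>0$ for small $\delta$. After scaling, $4|\Sigma|\le\int_\Sigma H^2\le\Lambda$, so Theorem~\ref{thm:haus} applies.

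Fix $z\in Z$, and put
\[
V=B_2(z)\setminus\bigcup_{z'\in Z\setminus\{z\}}\overline B_{1+\rho/2}(z'),\qquad b=x-\nu-z .
\]
On $\Sigma\cap V$ we have $|b|\le3$ and $|x-\nu-z'|\ge\rho/2$ for $z'\ne z$. So $|b|\le Cd_Z(x-\nu)$ there, and
\begin{equation}\label{eq:b}
\int_{\Sigma\cap V}|b|\le C\delta .
\end{equation}
Since $(x-z)\cdot\nu=1+b\cdot\nu$, every $\chi\in C_c^1(V)$ satisfies
\begin{equation}\label{eq:mass}
\int_\Sigma\chi=\int_\Omega\dv\bigl(\chi\,(x-z)\bigr)+O(\delta\|\chi\|_{C^1})=\int_{\partial B_1(z)}\chi+O(\delta\|\chi\|_{C^1}).
\end{equation}

\emph{Proof of (i).} Let $x_0\in\Sigma_\rho$, and let $z$ be the nearest center. Then $x_0$ is within $o(1)$ of $\partial B_1(z)$, and $B_{\rho/2}(x_0)\subset V$. Given $\kappa$, fix $s\le\rho/4$ small and then take $\delta$ small. By \eqref{eq:mass}, $\mu(B_s(x_0))\le(1+\kappa)\pi s^2$, and hence also $\|H\|_{L^2(B_s(x_0))}\le\kappa$. So (a), rescaled, gives a conformal chart $f$ with
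\[
f(D)\subset V,\qquad\Sigma\cap B_{s/4}(x_0)\subset f(D_{1/2}),\qquad\|\nabla(\nu\circ f)\|_{L^2(D)}\le C_0\psi,
\]
where $C_0$ is absolute. Its metric $e^{2w}|dy|^2$ has $e^w$ comparable to $s$.

Regard $b$ and $\nu$ as maps on $D$. Since $db=(\Id-A)df$ and $|\Id-A|^2=(H-2)^2-2\det(\Id-A)$,
\[
|\nabla b|^2=e^{2w}|\Id-A|^2=e^{2w}(H-2)^2\pm2\,\nu\cdot(\partial_1b\times\partial_2b),
\]
with a constant sign determined by the orientation. Take $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $D_{1/2}$, and put $a=\chi^3b$. Multiply the identity by $\chi^6$, integrate, and apply (b). If $\kappa$ is a small enough absolute constant, the Wente term is absorbed, and we get
\[
\|\nabla a\|_{L^2}^2\le C\delta^2+C\int_D\chi^4|b|^2 .
\]
By the H\"older and Sobolev inequalities and \eqref{eq:b},
\[
\int_D\chi^4|b|^2\le\|b\|_{L^1(D)}^{2/3}\|a\|_{L^4}^{4/3}\le C\delta^{2/3}\|\nabla a\|_{L^2}^{4/3}.
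\]
Thus $\|\nabla a\|_{L^2}\le C\delta$, and so $\|A-\Id\|_{L^2(\Sigma\cap B_{s/4}(x_0))}\le C\delta$. A bounded number of these balls cover $\Sigma_\rho$.

\emph{Proof of (ii).} By Theorem~\ref{thm:haus}, $S=\Sigma\cap B_{1+\rho}(z)$ is a closed surface, and $S\subset\Sigma_\rho$. By \eqref{eq:mass}, $|S|=4\pi+O(\delta)$. Hence $\int_SH^2=16\pi+O(\delta)$. Each component contributes at least $16\pi$, so $S$ is connected. By (i), $\|A^\circ\|_{L^2(S)}\le C\delta$. Now apply (c) after a dilation by $1+O(\delta)$.
\end{proof}

\section{Optimality of the estimates}\label{sec:sharp}

\textbf{The rate and the norms.}
Ellipsoids at distance $\kappa$ from the unit sphere have defect $O(\kappa)$ in every $L^a$, and $\D\ge c\kappa$ for every $Z$. So the linear rate is optimal. If we round the crease of the union of two fixed overlapping unit balls at scale $s$, then $\int|H-n|^a\le Cs^{1-a}\to0$ for $0<a<1$, while $\D\ge c$. So no exponent below one can be used in \eqref{eq:main}. Adding a tiny distant ball shows, as noted in \cite{JN}, that no exponent below $n$ can be used in Theorem~\ref{thm:haus}.

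\medskip
\textbf{The dependence on the area.}
Let $\Omega$ be the tube of radius $(n-1)/n$ about a circle of large radius $R$. Then $|\Sigma|$ is comparable to $R$ and $H=n+O(1/R)$, so $\int_\Sigma|H-n|\le C$. Since $|\Sigma|=\frac{n^2}{n-1}|\Omega|$, every $Z$ satisfies
\[
(n+1)\D(\Omega,Z)\ge|\Sigma|-(n+1)|\Omega|\ge cR .
\]
Thus the linear growth of the factor $1+|\Sigma|$ in \eqref{eq:main} is optimal. Moreover $\|H-n\|_{L^n}\to0$, so the area bound in Theorem~\ref{thm:haus} cannot be dropped.

\medskip
\textbf{Two balls joined by a neck.}
Consider a rotational graph $x_{n+1}=y(\varrho)$ with $y'=\tau(\gamma(\varrho))$, where $\tau(\gamma)=\gamma/\sqrt{1-\gamma^2}$. Its mean curvature with respect to the downward normal is $\varrho^{1-n}(\varrho^{n-1}\gamma)'$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ for $\varrho\le\frac12$ and $\chi=0$ for $\varrho\ge\frac34$. For small $\kappa>0$ take
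\[
\gamma(\varrho)=\varrho+\kappa\chi(\varrho)\varrho^{1-n},\qquad\text{so that}\qquad H=n+\kappa\chi'(\varrho)\varrho^{1-n}.
\]
Start the graph at height $0$ at the smallest root $a$ of $\gamma(a)=1$, so that $a^{n-1}/\kappa\to1$. For $\varrho\ge\frac34$ the graph lies on a unit sphere, centered at some height $1+h$. Close it with the rest of this sphere, and add the mirror image in $\{x_{n+1}=0\}$. Near the waist this is a Delaunay surface. So we obtain a smooth embedded hypersurface $\Sigma$, with $\|H-n\|_{L^\infty}\le C\kappa$, which converges to two tangent unit spheres as $\kappa\to0$. Since $\tau'\ge1$,
\[
h=\int_a^{3/4}\bigl(\tau(\gamma)-\tau(\varrho)\bigr)d\varrho-\int_0^a\tau(\varrho)\,d\varrho\ge\kappa\int_a^{1/2}\varrho^{1-n}d\varrho-a^2\ge c\,\omega_n(\kappa).
\]

Suppose the boundaries of some disjoint unit balls are within Hausdorff distance $t\le h$ of $\Sigma$. Then there are exactly two balls. The outer hemispheres of $\Sigma$ force their centers to lie within $Ct$ of $\pm(1+h)e_{n+1}$. The waist is then at distance at least $h-Ct$ from both balls, so $t\ge ch$. Hence $\omega_n$ is optimal, even for the $L^\infty$--defect.

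For $n=2$ these surfaces have $\int H^2\to32\pi$, and the Gauss--Bonnet theorem gives $\int_\Sigma|A-\Id|^2\to8\pi$. So $\Sigma_\rho$ cannot be replaced by $\Sigma$ in Theorem~\ref{thm:W22}. For $\Lambda>32\pi$, even a global linear $L^\infty$--estimate fails.

\medskip
\textbf{Two balls pressed together.}
Now take $\gamma=(\varrho-\kappa\chi\varrho^{1-n})_+$. After closing it up as before, we obtain a $C^{1,1}$ body with a flat face of radius $a=\kappa^{1/n}$ and $\int|H-n|\le C\kappa$. The center of its spherical part is at height $1-h$ above the face, where $h\to0$ and
\[
h\ge\kappa\int_a^{1/2}\varrho^{1-n}d\varrho,\qquad\text{so}\qquad h/\kappa\to\infty .
\]
Smooth the body slightly, and place a mirror copy opposite the face at distance $\kappa$. If this set $\Omega$ had $\D(\Omega,Z)\le C\kappa$, the outer half--balls would force $Z$ to consist of two points at distance $2-2h+O(\kappa)<2$. Thus the balls in Theorem~\ref{thm:main} cannot be required to be disjoint.

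\end{document}
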